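# Approximating the Spectral Norm of a Tensor below the $\sqrt d$ Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well the spectral norm of an arbitrary $d\times d\times d$ tensor can be approximated in polynomial time. Unfolding the tensor into a matrix gives the factor $\sqrt d$, and known polynomial-time algorithms do not improve its exponent. We give a deterministic polynomial-time algorithm that approximates the value of the norm within $O(d^{5/16+\varepsilon})$, for every fixed $\varepsilon>0$. For every order $r\ge3$, this lowers the exponent $r/2-1$ by almost $3/16$. For the best separable state problem, it lowers the multiplicative factor from $d$ to $O(d^{5/8+\varepsilon})$. The algorithm contracts one tensor network of constant size. Its analysis rests on an entropy bound for Kronecker powers of the input.

## 1 Introduction

Let $\mathcal T$ be a real $d\times\dots\times d$ tensor of order $r\ge3$, viewed as an $r$-linear form. We want to compute its spectral (or injective) norm
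$$
\|\mathcal T\|=\max_{\|x_1\|=\dots=\|x_r\|=1}\mathcal T(x_1,\dots,x_r).
$$
This number determines the error of the best rank-one approximation. For a symmetric tensor, it is the maximum modulus of the associated polynomial on the unit sphere (Banach, 1938). Computing it is NP-hard (Hillar and Lim, 2013), so one looks for an efficiently computable $U$ with $\|\mathcal T\|\le U\le\alpha\|\mathcal T\|$ and $\alpha$ as small as possible.

The operator norm of the $d\times d^{r-1}$ unfolding achieves $\alpha=d^{r/2-1}$. He, Li and Zhang (2010) found vectors attaining this guarantee. So (2011), building on Khot and Naor (2008), obtained the factor $O((d/\log d)^{r/2-1})$. Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani (2017) obtained $O((d/q)^{r/2-1})$ in time $d^{O(q)}$. With their trade-off, any decrease of the exponent costs time $\exp(d^{\Omega(1)})$. See Ghosh (2026) and Tang, Han and Zhang (2026) for recent accounts.

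Smaller exponents are known for special inputs. The exponent $r/4-1/2$ is attained for polynomials with nonnegative coefficients (Bhattiprolu, Ghosh, et al., 2017). Up to logarithms, it is also attained for random tensors (Hopkins, Shi and Steurer, 2015; Bhattiprolu, Guruswami and Lee, 2017). Hopkins and Tiegel (2026) obtained polynomial improvements for $2\to q$ norms of matrices, and asked about an extension to the best separable state problem. For that problem, the known algorithms that beat the spectral factor $d$ by a power of $d$ have subexponential running times (Barak, Kothari and Steurer, 2017; Anderson, Hopkins and Rajaraman, 2026; Jeronimo, Wu and Xu, 2026).

To our knowledge, it has remained open, already for $r=3$, whether the exponent $r/2-1$ can be lowered in polynomial time for all tensors.

**Contribution.** We show that it can. For $r=3$, we approximate the value of the norm within $2d^{5/16+\varepsilon}$, with no assumption on the input. Random tensors suggest that no efficient algorithm has exponent below $1/4$, so this removes three quarters of the gap between $1/2$ and $1/4$. We deduce polynomial improvements for every order $r$ and for the best separable state problem.

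**Paper structure.** Section 2 contains the algorithm, its guarantees and its limitations. The proofs are in the appendices, and Appendix C outlines the argument.

**Notation.** We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix or tensor. The Frobenius and trace norms are $\|\cdot\|_{\mathrm F}$ and $\|\cdot\|_1$, and $[n]=\{1,\dots,n\}$. A tensor $\mathcal T\in\mathbb R^{d_1\times d_2\times n}$ has slices $T_1,\dots,T_n$ defined by $\mathcal T(x,y,z)=\sum_cz_c\,x^\top T_cy$. Thus
$$
\|\mathcal T\|=\max_{\|z\|=1}\Big\|\sum_cz_cT_c\Big\|. \tag{1}
$$
We let $\Lambda(\mathcal T)=\|\sum_cT_cT_c^\top\|^{1/2}$ be the operator norm of the first unfolding. The Kronecker product of two third-order tensors is the third-order tensor given by
$$
(\mathcal S\boxtimes\mathcal R)(x\otimes x',\,y\otimes y',\,z\otimes z')=\mathcal S(x,y,z)\,\mathcal R(x',y',z').
$$
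The slices of the power $\mathcal T^{\boxtimes m}$ are $T_{\mathbf c}=T_{c_1}\otimes\dots\otimes T_{c_m}$, for $\mathbf c\in[n]^m$.

## 2 Main results

We begin with a tensor $\mathcal T\in\mathbb R^{d\times d\times n}$ whose slices are symmetric. All other cases reduce to this one. For a unit vector $x$, we have $\sum_c\|T_cx\|^2=\sum_{b\le d}\|\mathcal T(e_b,x,\cdot)\|^2$, and hence
$$
\|\mathcal T\|\le\Lambda(\mathcal T)\le\sqrt d\,\|\mathcal T\|. \tag{2}
$$

The algorithm maintains a vector $W\in(\mathbb R^d)^{\otimes m}$ that correlates with $x^{\otimes m}$, where $x$ is the unknown maximizer. Each round contracts $W$ with a Kronecker power of $\mathcal T$, and then attaches $k$ copies of the result to a cycle of further Kronecker powers.

> **Algorithm 1.**
>
> **Input:** symmetric matrices $T_1,\dots,T_n\in\mathbb R^{d\times d}$, an even integer $k\ge2$, a number of rounds $t\ge1$.
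>
> Set $m_0=2$ and $W_0=\sum_{a\le d}e_a\otimes e_a$.
>
> For $j=0,\dots,t-1$, with $m=m_j$:
>
> 1. Let $A\in\mathbb R^{d^m\times n^m}$ be the matrix with columns $T_{\mathbf c}W_j$, $\mathbf c\in[n]^m$.
> 2. For $i\in[d^m]$, let $S_i=\sum_{\mathbf c}A_{i\mathbf c}T_{\mathbf c}$.
> 3. Set $m_{j+1}=km$, and define $W_{j+1}\in(\mathbb R^{d^m})^{\otimes k}$ by $(W_{j+1})_{i_1\dots i_k}=\operatorname{Tr}(S_{i_1}\cdots S_{i_k})$.
>
> **Output:** $U=\|W_t\|^{1/(2tm_t)}$.

The matrices $S_i$ can be computed from $W_j$ and the $d^4$ numbers $Q_{ab,a'b'}=\sum_c(T_c)_{ab}(T_c)_{a'b'}$, without forming $A$. The algorithm therefore takes $O(nd^4)+d^{O(k^t)}$ arithmetic operations. For fixed $k$ and $t$, the number $\|W_t\|^2$ is a polynomial of constant degree in the input. On rational inputs it can be evaluated exactly in polynomial time.

**Theorem 2.1.** *For every $\mathcal T\in\mathbb R^{d\times d\times n}$ with symmetric slices, the output of Algorithm 1 satisfies*
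$$
\|\mathcal T\|\le U\le2^{3/8}\,d^{\frac1{2k}+\frac1{8t}}\,\Lambda(\mathcal T)^{5/8}\,\|\mathcal T\|^{3/8}\le2^{3/8}\,d^{\frac5{16}+\frac1{2k}+\frac1{8t}}\,\|\mathcal T\|.
$$

The proof is in Appendix D. The middle bound adapts to the input. Up to an arbitrarily small power of $d$, the approximation factor is the $5/16$-th power of the effective dimension $\Lambda(\mathcal T)^2/\|\mathcal T\|^2$, whereas the unfolding loses its square root. The bound does not depend on $n$, which gives two consequences, proved in Appendix B.

**Corollary 2.2.** *Fix $r\ge3$ and $\varepsilon>0$. There is a deterministic polynomial-time algorithm that, given a real $d\times\dots\times d$ tensor $\mathcal T$ of order $r$, returns $U$ with*
$$
\|\mathcal T\|\le U\le2\,d^{\frac r2-1-\frac3{16}+\varepsilon}\,\|\mathcal T\|.
$$
*The same factor holds for the maximum modulus of a homogeneous polynomial of degree $r$ on the unit sphere of $\mathbb R^d$.*

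For a positive semidefinite operator $M$ on $\mathbb C^d\otimes\mathbb C^d$, the best separable state value is
$$
h_{\mathrm{Sep}}(M)=\max_{\|x\|=\|y\|=1}\langle x\otimes y,M(x\otimes y)\rangle.
$$

**Corollary 2.3.** *Fix $\varepsilon>0$. There is a deterministic polynomial-time algorithm that, given $M\succeq0$, returns $V$ with $h_{\mathrm{Sep}}(M)\le V\le6\,d^{5/8+\varepsilon}\,h_{\mathrm{Sep}}(M)$.*

For comparison, the trade-off of Bhattiprolu, Ghosh, et al. (2017) reaches the factor $d^{5/16}$ for cubic forms at $q\approx d^{3/8}$, with running time $d^{O(d^{3/8})}$.

The results have three limitations. First, Algorithm 1 returns a certified upper bound on the norm, and not vectors that nearly attain it. We do not improve the known factor for finding such vectors. Second, the running time is $d^{(1/\varepsilon)^{O(1/\varepsilon)}}$, so the algorithm is not practical. Third, we do not claim that $5/16$ is optimal. A factor $d^{1/4-c}$ would detect a rank-one spike of size $d^{3/4-c/2}$ in a standard Gaussian tensor, a task for which sum-of-squares lower bounds are known (Hopkins et al., 2017). The range between $1/4$ and $5/16$ remains open.

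## References

- R. Alicki and M. Fannes. Continuity of quantum conditional information. *J. Phys. A* 37, 2004.
- P. Anderson, S. B. Hopkins and A. Rajaraman. A simple algorithm for best separable state. arXiv:2608.10147, 2026.
- T. Austin. Multi-variate correlation and mixtures of product measures. *Kybernetika* 56, 2020.
- S. Banach. Über homogene Polynome in $(L^2)$. *Studia Math.* 7, 1938.
- B. Barak, P. Kothari and D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC, 2017.
- V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee and M. Tulsiani. Weak decoupling, polynomial folds, and approximate optimization over the sphere. FOCS, 2017.
- V. Bhattiprolu, V. Guruswami and E. Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. RANDOM, 2017.
- F. Brandão and A. Harrow. Product-state approximations to quantum states. *Comm. Math. Phys.* 342, 2016.
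- F. Brandão, M. Piani and P. Horodecki. Generic emergence of classical features in quantum Darwinism. *Nat. Commun.* 6, 2015.
- M. Ghosh. Random harmonics and LP integrality gaps for polynomial optimization on the sphere. arXiv:2611.08836, 2026.
- A. Harrow and A. Montanaro. Testing product states, quantum Merlin–Arthur games and tensor optimization. *J. ACM* 60, 2013.
- P. Hayden and A. Winter. Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$. *Comm. Math. Phys.* 284, 2008.
- S. He, Z. Li and S. Zhang. Approximation algorithms for homogeneous polynomial optimization with quadratic constraints. *Math. Program.* 125, 2010.
- C. Hillar and L.-H. Lim. Most tensor problems are NP-hard. *J. ACM* 60, 2013.
- S. B. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm and D. Steurer. The power of sum-of-squares for detecting hidden structures. FOCS, 2017.
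- S. B. Hopkins, J. Shi and D. Steurer. Tensor principal component analysis via sum-of-squares proofs. COLT, 2015.
- S. B. Hopkins and S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.
- R. Jain, J. Radhakrishnan and P. Sen. A property of quantum relative entropy with an application to privacy in quantum communication. *J. ACM* 56, 2009.
- F. G. Jeronimo, P. Wu and H. Xu. Optimal quantum de Finetti theorems via argmax rounding. arXiv:2608.02590, 2026.
- S. Khot and A. Naor. Linear equations modulo 2 and the $L_1$ diameter of convex bodies. *SIAM J. Comput.* 38, 2008.
- A. Moitra and A. Wein. Spectral methods from tensor networks. STOC, 2019.
- A. Montanaro. Weak multiplicativity for random quantum channels. *Comm. Math. Phys.* 319, 2013.
- M. Nussbaum and A. Szkoła. The Chernoff lower bound for symmetric quantum hypothesis testing. *Ann. Statist.* 37, 2009.
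- G. Pisier. The operator Hilbert space OH, complex interpolation and tensor norms. *Mem. Amer. Math. Soc.* 122, 1996.
- A. M.-C. So. Deterministic approximation algorithms for sphere constrained homogeneous polynomial optimization problems. *Math. Program.* 129, 2011.
- R. Tang, Y. Han and A. R. Zhang. From reverse detection–estimation gaps to computational lower bounds for norm approximation. arXiv:2604.00966, 2026.
- M. Wilde. *Quantum Information Theory*, 2nd edition. Cambridge University Press, 2017.
- A. Winter. Tight uniform continuity bounds for quantum entropies. *Comm. Math. Phys.* 347, 2016.

## Appendix A. Further notation and standard tools

This section is used only in Appendix E. All spaces in it are complex and finite-dimensional, and logarithms are natural.

A *state* is a positive semidefinite matrix of trace one. The *marginal* of a vector $y\in H\otimes K$ on $H$ is the partial trace $\operatorname{Tr}_K(yy^*)$. Entropy and relative entropy are
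$$
\mathsf S(\rho)=-\operatorname{Tr}\rho\log\rho,\qquad \mathrm{KL}(\rho,\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma).
$$
If $\rho$ is a state on a tensor product with marginals $\rho_j$, then $\mathrm{KL}(\rho,\bigotimes_j\rho_j)=\sum_j\mathsf S(\rho_j)-\mathsf S(\rho)$.

We use concavity of $\mathsf S$ and Pinsker's inequality $\|\rho-\sigma\|_1^2\le2\,\mathrm{KL}(\rho,\sigma)$; see Wilde (2017). We also use the continuity bound of Alicki and Fannes (2004), in the form of Winter (2016, Lemma 2). Let $\rho$ be a state on $\mathbb C^D\otimes K$ with marginals $\rho_1,\rho_2$. If $\|\rho-\rho_1\otimes\rho_2\|_1\le2\delta$, that bound gives
$$
\mathsf S(\rho_1)+\mathsf S(\rho_2)-\mathsf S(\rho)\le g(\delta):=2\delta\log D+(1+\delta)\log(1+\delta)-\delta\log\delta. \tag{3}
$$
The function $g$ is increasing and concave on $[0,\infty)$, and it does not depend on $K$.

Fix positive semidefinite $D\times D$ matrices $E_1,\dots,E_q$ that sum to $I$ and span all matrices. To obtain them, scale down a basis of positive semidefinite matrices and add the complement of its sum. There are then matrices $F_y$ with $Z=\sum_y\operatorname{Tr}(E_yZ)F_y$ for all $Z$. Put
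$$
\kappa=\max_y\|F_y\|_1,\qquad f(\chi)=g(\kappa\sqrt\chi).
$$
The function $f$ is continuous, increasing and concave, and $f(0)=0$. Both $q$ and $f$ depend only on $D$.

For $\rho$ as above, define probabilities $p_y$ and states $\tau_y$ on $K$ by $p_y\tau_y=\operatorname{Tr}_{\mathbb C^D}((E_y\otimes I)\rho)$. We claim that
$$
\mathsf S(\rho_1)+\mathsf S(\rho_2)-\mathsf S(\rho)\le f(\chi),\qquad\text{where }\chi=\mathsf S(\rho_2)-\sum_yp_y\mathsf S(\tau_y). \tag{4}
$$
Indeed, $\rho-\rho_1\otimes\rho_2=\sum_yF_y\otimes p_y(\tau_y-\rho_2)$ and $\chi=\sum_yp_y\mathrm{KL}(\tau_y,\rho_2)$. By Pinsker's and Jensen's inequalities, $\|\rho-\rho_1\otimes\rho_2\|_1\le\kappa\sqrt{2\chi}$. Now apply (3).

## Appendix B. Proofs of Corollaries 2.2 and 2.3

We may assume $\varepsilon\le1/4$. Choose $k,t$ with $\frac1{2k}+\frac1{8t}\le\varepsilon/2$. By (1), replacing each slice $T_c$ with the symmetric matrix
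$$
\begin{pmatrix}0&T_c\\T_c^\top&0\end{pmatrix}
$$
preserves the spectral norm. Theorem 2.1 therefore applies to every tensor in $\mathbb R^{d\times d\times n}$, with factor $2^{3/8}(2d)^{5/16+\varepsilon/2}$.

*Proof of Corollary 2.2.* Merge the modes $3,\dots,r$ to obtain $\widehat{\mathcal T}\in\mathbb R^{d\times d\times d^{r-2}}$. For unit vectors $x,y$,
$$
\|\widehat{\mathcal T}(x,y,\cdot)\|^2=\sum_{a_4,\dots,a_r}\|\mathcal T(x,y,\cdot,e_{a_4},\dots,e_{a_r})\|^2\le d^{r-3}\|\mathcal T\|^2.
$$
Hence $\|\mathcal T\|\le\|\widehat{\mathcal T}\|\le d^{(r-3)/2}\|\mathcal T\|$. Run the algorithm on $\widehat{\mathcal T}$ and note that $\frac{r-3}2+\frac5{16}=\frac r2-1-\frac3{16}$. The resulting constant is below $2$, which leaves room to round the final root upward. The statement for polynomials follows from Banach's theorem that $\|\mathcal T\|=\max_{\|x\|=1}|\mathcal T(x,\dots,x)|$ for symmetric $\mathcal T$. ∎

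*Proof of Corollary 2.3.* Write $M=\sum_cv_cv_c^*$. The real and imaginary parts of $\langle v_c,x\otimes y\rangle$ are real bilinear forms on $\mathbb R^{2d}\times\mathbb R^{2d}$. The tensor $\mathcal T$ with these forms as slices satisfies $\|\mathcal T\|^2=h_{\mathrm{Sep}}(M)$. Return $V=U^2$. The factor is
$$
2^{3/4}(4d)^{5/8+\varepsilon}<6d^{5/8+\varepsilon}.
$$
Each number $Q_{ab,a'b'}$ is zero or, up to sign, the real or imaginary part of an entry of $M$. So the vectors $v_c$ need not be computed. ∎

## Appendix C. Proof sketch for Theorem 2.1

The lower bound on $U$ comes from the optimality conditions at a maximizer. For the upper bound, we must control the norms of Kronecker powers of $\mathcal T$. The spectral norm is far from multiplicative (Hayden and Winter, 2008), but the following weaker bound suffices.

**Theorem C.1.** *Let $\mathcal T$ be a real third-order tensor, and put $\Omega=(2\Lambda(\mathcal T)\|\mathcal T\|)^{1/2}$. Then $\|\mathcal T^{\boxtimes m}\|\le\Omega^m$ for every $m\ge1$.*

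Bounds of this kind are known as weak multiplicativity. The question goes back to Harrow and Montanaro (2013), and Montanaro (2013) treated random inputs. We need the bound for all inputs, so we include a full proof in Appendix E.

Write $\Lambda=\Lambda(\mathcal T)$. A round of Algorithm 1 attaches two copies of $\mathcal T^{\boxtimes m}$ to each copy of $W$. The first produces the matrix $A$. Its Frobenius norm is at most $\Lambda^m\|W\|$, and its operator norm is at most $\Omega^m\|W\|$. The second lies on the cycle and costs $\Omega^m$.

The gain comes from the cycle, whose bound involves only the Schatten 4-norm of $A$. That norm is at most the geometric mean of the two norms above. The cost per copy of $\mathcal T$ is therefore
$$
\Theta=(\Omega^3\Lambda)^{1/4}=2^{3/8}\Lambda^{5/8}\|\mathcal T\|^{3/8},
$$
instead of $\Lambda$. For earlier uses of tensor networks in spectral algorithms on random inputs, see Moitra and Wein (2019).

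## Appendix D. Proof of Theorem 2.1

Write $B=\|\mathcal T\|$, and assume $B>0$, since otherwise $U=0$. Let $\Lambda,\Omega,\Theta$ be as in Appendix C.

**Step 1. Optimality conditions.** The slices are symmetric. By (1), there are unit vectors $x,z$ with $(\sum_cz_cT_c)x=Bx$, after a change of sign of $z$ if necessary. The vector $(x^\top T_cx)_c$ has norm at most $B$, and its inner product with $z$ is $B$. So it equals $Bz$, and $\sum_c(x^\top T_cx)T_cx=B^2x$. Taking tensor powers, we obtain for $X=x^{\otimes m}$
$$
\sum_{\mathbf c\in[n]^m}(X^\top T_{\mathbf c}X)\,T_{\mathbf c}X=B^{2m}X. \tag{5}
$$

**Step 2. Lower bound.** Consider round $j$, with $m=m_j$. The matrix
$$
S=\sum_iX_iS_i=\sum_{\mathbf c}(X^\top T_{\mathbf c}W_j)\,T_{\mathbf c}
$$
is symmetric, and (5) gives $X^\top SX=B^{2m}\langle W_j,X\rangle$. Since $k$ is even and $\|X\|=1$,
$$
\langle W_{j+1},X^{\otimes k}\rangle=\operatorname{Tr}S^k\ge(X^\top SX)^k=\big(B^{2m}\langle W_j,X\rangle\big)^k.
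$$
Starting from $\langle W_0,x^{\otimes2}\rangle=1$, induction gives $\langle W_j,x^{\otimes m_j}\rangle\ge B^{2jm_j}$. Hence $\|W_t\|\ge B^{2tm_t}$, that is, $U\ge B$.

**Step 3. Bounding the norms of $A$.** For unit vectors $Y,Z$, we have $Y^\top AZ=\mathcal T^{\boxtimes m}(Y,W_j,Z)$. Theorem C.1 thus gives $\|A\|\le\Omega^m\|W_j\|$. Moreover,
$$
\|A\|_{\mathrm F}^2=W_j^\top\Big(\sum_cT_c^2\Big)^{\otimes m}W_j\le\Lambda^{2m}\|W_j\|^2.
$$
Consequently,
$$
\|A^\top A\|_{\mathrm F}\le\|A\|\,\|A\|_{\mathrm F}\le(\Omega\Lambda)^m\|W_j\|^2. \tag{6}
$$

**Step 4. Bounding the cycle.** Consider the symmetric $d^{2m}\times d^{2m}$ matrix
$$
G=\sum_iS_i\otimes S_i=\sum_{\mathbf c,\mathbf c'}(A^\top A)_{\mathbf c\mathbf c'}\,T_{\mathbf c}\otimes T_{\mathbf c'}.
$$
It is a combination of the slices of $\mathcal T^{\boxtimes2m}$, with a coefficient vector of norm $\|A^\top A\|_{\mathrm F}$. By (1), Theorem C.1 and (6),
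$$
\|G\|\le\Omega^{2m}(\Omega\Lambda)^m\|W_j\|^2=\Theta^{4m}\|W_j\|^2.
$$
Since $\operatorname{Tr}(P)^2=\operatorname{Tr}(P\otimes P)$ for every square matrix $P$,
$$
\|W_{j+1}\|^2=\sum_{i_1,\dots,i_k}\operatorname{Tr}(S_{i_1}\cdots S_{i_k})^2=\operatorname{Tr}G^k\le d^{2m}\big(\Theta^{4m}\|W_j\|^2\big)^k.
$$

**Step 5. Final bound.** Raising the last inequality to the power $1/(2km)$ yields
$$
\|W_{j+1}\|^{1/m_{j+1}}\le d^{1/k}\,\Theta^2\,\|W_j\|^{1/m_j}.
$$
We have $\|W_0\|^{1/m_0}=d^{1/4}$, so
$$
U^{2t}=\|W_t\|^{1/m_t}\le d^{1/4+t/k}\,\Theta^{2t}.
$$
This is the second inequality of the theorem. The third follows from (2). ∎

## Appendix E. Proof of Theorem C.1

Assume $\mathcal T\ne0$, and pad it with zeros so that all three modes have dimension $D$. We use $E_y$, $q$ and $f$ from Appendix A. Let $\|\cdot\|_{\mathbb C}$ denote the maximum modulus of a trilinear form over complex unit vectors, and put $\nu_m=\|\mathcal T^{\boxtimes m}\|_{\mathbb C}$.

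**Step 1. Reduction to large powers.** We have $\nu_{m+m'}\ge\nu_m\nu_{m'}$ and $0<\nu_m\le\|\mathcal T\|_{\mathrm F}^m$. By Fekete's lemma,
$$
\gamma:=\sup_m\nu_m^{1/m}=\lim_{m\to\infty}\nu_m^{1/m}<\infty. \tag{7}
$$
It suffices to prove $\gamma\le\Omega$. In doing so we may take $m$ arbitrarily large compared with $D$.

**Step 2. Cutting a Kronecker product.** For a real third-order tensor $\mathcal S$, viewed as a vector, and positive semidefinite matrices $\rho_1,\rho_2,\rho_3$ acting on its modes, define
$$
N(\mathcal S;\rho_1,\rho_2,\rho_3)=\big\langle\mathcal S,(\sqrt{\rho_1}\otimes\sqrt{\rho_2}\otimes\sqrt{\rho_3})\,\mathcal S\big\rangle^{1/2}.
$$
This quantity is homogeneous of degree $1/4$ in each $\rho_i$. It is monotone in each $\rho_i$, because the square root is operator monotone. It factorizes when $\mathcal S$ is a Kronecker product and each $\rho_i$ is a matching tensor product. We use two further properties, proved in Sections E.1 and E.2.

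**Lemma E.1.** *Let $\mathcal S$ and $\mathcal R$ be real third-order tensors, with complexified mode spaces $H_i$ and $K_i$. Let $z_i\in H_i\otimes K_i$ have norm at most one and marginal $\rho_i$ on $H_i$. Then*
$$
|(\mathcal S\boxtimes\mathcal R)(z_1,z_2,z_3)|\le N(\mathcal S;\rho_1,\rho_2,\rho_3)\,\|\mathcal R\boxtimes\mathcal R\|_{\mathbb C}^{1/2}.
$$

**Lemma E.2.** *For all states $\sigma_1,\sigma_2,\sigma_3$ on $\mathbb C^D$, we have $N(\mathcal T;\sigma_1,\sigma_2,\sigma_3)\le\Omega$.*

**Step 3. Finding nearly independent factors.** Let $x\in(\mathbb C^D)^{\otimes m}$ be a unit vector. For $M\subset[m]$ and $w\in[q]^M$, let $E_w$ act as $E_{w_j}$ on each factor $j\in M$, and as the identity elsewhere. Put
$$
p_w=\langle x,E_wx\rangle,\qquad x_w=E_w^{1/2}x/\sqrt{p_w}.
$$
We omit all $w$ with $p_w=0$; for these, $E_wx=0$. For $J$ disjoint from $M$, let $\rho_{J|w}$ be the marginal of $x_w$ on the factors in $J$. Define
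$$
\sigma_{J|w}=\bigotimes_{j\in J}\rho_{\{j\}|w},\qquad C_x(J|M)=\sum_wp_w\,\mathrm{KL}(\rho_{J|w},\sigma_{J|w}).
$$

**Lemma E.3.** *Let $u\ge2$ and $v\ge1$ be integers, let $m=2vu^{2u}$, and put*
$$
\eta_u=\frac{3\log D}u+3f\Big(\frac{2\log D}u\Big).
$$
*For any unit vectors $x_1,x_2,x_3\in(\mathbb C^D)^{\otimes m}$, there are disjoint sets $J,M\subset[m]$ with $\ell:=|J|\ge v$ and $|M|=\ell/u$, such that $C_{x_i}(J|M)\le\eta_u\ell$ for $i=1,2,3$.*

The proof is in Section E.3. Note that $\eta_u\to0$ as $u\to\infty$. Apply the lemma to unit vectors with $|\mathcal T^{\boxtimes m}(x_1,x_2,x_3)|=\nu_m$, and fix the resulting $J$, $M$ and $\ell$.

**Step 4. From relative entropy to domination.** The next lemma is proved in Section E.4.

**Lemma E.4.** *Let $y\in H\otimes K$ be a unit vector with marginal $\rho$ on $H$. Let $\sigma$ be a state with $\mathrm{KL}(\rho,\sigma)<\infty$, and let $L>0$. There is a vector $y'$ with $\|y'\|\le1$, whose marginal on $H$ is $\preceq e^{2L}\sigma$, and which satisfies*
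$$
\|y-y'\|^2\le\frac{\mathrm{KL}(\rho,\sigma)+1}L+e^{-2L}.
$$

Take $L=50(\eta_u\ell+1)$, and let $x$ be one of $x_1,x_2,x_3$. Apply Lemma E.4 to each $x_w$, with $\sigma=\sigma_{J|w}$, to obtain $x_w'$. Set
$$
z_w=\sqrt{p_w}\,E_w^{1/2}x_w',\qquad x'=\sum_wz_w.
$$
Since $\sum_wE_w=I$, we have $x=\sum_w\sqrt{p_w}E_w^{1/2}x_w$. For the same reason, $\|\sum_wE_w^{1/2}a_w\|^2\le\sum_w\|a_w\|^2$ for any vectors $a_w$. Therefore $\|x'\|\le1$ and
$$
\|x-x'\|^2\le\sum_wp_w\|x_w-x_w'\|^2\le\frac1{50}+e^{-100}\le\frac1{36}. \tag{8}
$$
The sum defining $x'$ has at most $q^{\ell/u}$ terms, each of norm at most one. The operator $E_w\preceq I$ acts outside $J$, so the marginal of $z_w$ on $J$ is $\preceq e^{2L}\sigma_{J|w}$.

**Step 5. Final bound.** Replace $x_1,x_2,x_3$ by $x_1',x_2',x_3'$ one at a time. By (8), each replacement changes the value of $\mathcal T^{\boxtimes m}$ by at most $\nu_m/6$. Thus
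$$
|\mathcal T^{\boxtimes m}(x_1',x_2',x_3')|\ge\nu_m/2.
$$
Expand the left-hand side into at most $q^{3\ell/u}$ terms. Apply Lemma E.1 to each term, with $\mathcal S=\mathcal T^{\boxtimes\ell}$ on the factors in $J$ and $\mathcal R=\mathcal T^{\boxtimes(m-\ell)}$ on the others.

The three marginals on $J$ are dominated by $e^{2L}$ times product states. The properties of $N$ and Lemma E.2 therefore give $N\le e^{3L/2}\Omega^\ell$. By (7), $\|\mathcal R\boxtimes\mathcal R\|_{\mathbb C}^{1/2}\le\gamma^{m-\ell}$. Hence
$$
\nu_m/2\le q^{3\ell/u}\,e^{75(\eta_u\ell+1)}\,\Omega^\ell\,\gamma^{m-\ell},
$$
which rearranges to
$$
\frac\gamma\Omega\le q^{3/u}\,e^{75\eta_u}\Big(2e^{75}\,\frac{\gamma^m}{\nu_m}\Big)^{1/\ell}.
$$
Fix $u$ and let $v\to\infty$. Then $\ell\to\infty$ and $m/\ell\le2u^{2u}$, so the last factor tends to one by (7). Letting $u\to\infty$ now gives $\gamma\le\Omega$. ∎

### E.1 Proof of Lemma E.1

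The argument is a trilinear form of Haagerup's Cauchy–Schwarz inequality (see Pisier, 1996). Take Schmidt decompositions $z_i=\sum_as^i_a\,e^i_a\otimes h^i_a$. Then $\sqrt{\rho_i}=\sum_as_a^i\,e_a^i(e_a^i)^*$. Write
$$
\pi_{abc}=s^1_as^2_bs^3_c,\qquad \mathcal S_{abc}=\mathcal S(e^1_a,e^2_b,e^3_c),\qquad \mathcal R_{abc}=\mathcal R(h^1_a,h^2_b,h^3_c).
$$
We have
$$
|(\mathcal S\boxtimes\mathcal R)(z_1,z_2,z_3)|=\Big|\sum\pi_{abc}\mathcal S_{abc}\mathcal R_{abc}\Big|\le\Big(\sum\pi_{abc}|\mathcal S_{abc}|^2\Big)^{1/2}\Big(\sum\pi_{abc}|\mathcal R_{abc}|^2\Big)^{1/2}.
$$
The first factor is $N(\mathcal S;\rho_1,\rho_2,\rho_3)$. Since $\mathcal R$ is real, the last sum is the value of $\mathcal R\boxtimes\mathcal R$ at the three vectors $\sum_as^i_a\,h^i_a\otimes\overline{h^i_a}$. Their norms are $\|z_i\|\le1$. ∎

### E.2 Proof of Lemma E.2

Diagonalize $\sqrt{\sigma_i}=\sum_as^i_a\,e^i_a(e^i_a)^*$, so that $\sum_a(s^i_a)^2=1$. Put $\tau_{abc}=|\mathcal T(e^1_a,e^2_b,e^3_c)|^2$.

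By the definition of $\Lambda$, we have $\sum_{b,c}\tau_{abc}\le\Lambda(\mathcal T)^2$ for every $a$. Splitting complex unit vectors $y,z$ into real and imaginary parts gives $\|\mathcal T(\cdot,y,z)\|\le2\|\mathcal T\|$. So $\sum_a\tau_{abc}\le4\|\mathcal T\|^2$ for all $b,c$. By the Cauchy–Schwarz inequality,
$$
N^2=\sum s^1_as^2_bs^3_c\,\tau_{abc}\le\Big(\sum(s^1_a)^2\tau_{abc}\Big)^{1/2}\Big(\sum(s^2_bs^3_c)^2\tau_{abc}\Big)^{1/2}\le2\Lambda(\mathcal T)\|\mathcal T\|.\qquad∎
$$

### E.3 Proof of Lemma E.3

Removing correlations by measuring some of the factors is a technique of Brandão and Harrow (2016); see also Brandão, Piani and Horodecki (2015). Austin (2020) studies related decompositions of classical measures. Here the measured set must be much smaller than the decorrelated one, which we arrange by choosing the scale.

**Step 1. An inequality for averaged entropies.** Fix a unit vector $x$ and put $\mathsf S(J|M)=\sum_wp_w\mathsf S(\rho_{J|w})$. This number lies in $[0,|J|\log D]$. By concavity, it does not increase when $M$ grows.

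Let $R$, $M$ and $\{j\}$ be disjoint. Apply (4) to $\rho_{\{j\}\cup R|w}$ and average over $w$. By concavity of $f$,
$$
\mathsf S(\{j\}|M)+\mathsf S(R|M)-\mathsf S(R\cup\{j\}|M)\le f\big(\mathsf S(R|M)-\mathsf S(R|M\cup\{j\})\big).
$$
Let $s(a,b)$ be the average of $\mathsf S(J|M)$ over all disjoint pairs with $|J|=a$ and $|M|=b$. It is nonincreasing in $b$, and $s(0,b)=0$. Averaging the last inequality gives, for $a+b<m$,
$$
s(1,b)+s(a,b)-s(a+1,b)\le f\big(s(a,b)-s(a,b+1)\big). \tag{9}
$$

**Step 2. Telescoping.** Let $b_0<b_1$ and $\ell+b_1\le m$. Sum (9) over $a=0,\dots,\ell-1$, and average over $b=b_0,\dots,b_1-1$.

The left-hand side becomes the average of $\ell s(1,b)-s(\ell,b)$. By monotonicity in $b$, this is at least $\ell s(1,b_1)-s(\ell,b_0)$. On the right-hand side, Jensen's inequality and telescoping in $b$ give at most $\ell f\big(\ell\log D/(b_1-b_0)\big)$. Hence
$$
\ell s(1,b_0)-s(\ell,b_0)\le\ell\Big[s(1,b_0)-s(1,b_1)+f\Big(\frac{\ell\log D}{b_1-b_0}\Big)\Big]. \tag{10}
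$$
The left-hand side of (10) is the average of $C_x(J|M)$ over disjoint pairs with $|J|=\ell$ and $|M|=b_0$.

**Step 3. Choosing the scale.** Let $h(b)$ be the sum of the quantities $s(1,b)$ for $x_1,x_2,x_3$. It is nonincreasing, with values in $[0,3\log D]$. So some $i\in\{0,\dots,u-1\}$ satisfies
$$
h(vu^{2i})-h(vu^{2i+2})\le\frac{3\log D}u.
$$
Take $b_0=vu^{2i}$, $\ell=ub_0$ and $b_1=u^2b_0$. Then $\ell+b_1\le m$ and $\ell/(b_1-b_0)\le2/u$. By (10), the average of $C_{x_1}(J|M)+C_{x_2}(J|M)+C_{x_3}(J|M)$ is at most $\eta_u\ell$. Choose a pair $(J,M)$ that does not exceed the average. The three terms are nonnegative, so each is at most $\eta_u\ell$. ∎

### E.4 Proof of Lemma E.4

This is a version of the substate theorem of Jain, Radhakrishnan and Sen (2009). We prove it directly, using the distribution of Nussbaum and Szkoła (2009).

**Step 1. Construction.** Take a Schmidt decomposition $y=\sum_a\sqrt{\lambda_a}\,e_a\otimes g_a$ and a spectral decomposition $\sigma=\sum_b\mu_bh_bh_b^*$, keeping only positive $\lambda_a$ and $\mu_b$. Since the relative entropy is finite, $e_a=\sum_bV_{ba}h_b$ for a matrix $V$ with orthonormal columns. Put $\tilde\mu_b=e^{2L}\mu_b$ and
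$$
y'=\sum_{a,b}\frac{\tilde\mu_b}{\tilde\mu_b+\lambda_a}\sqrt{\lambda_a}\,V_{ba}\,h_b\otimes g_a.
$$
Each coordinate of $y$ has been multiplied by a number in $[0,1]$, so $\|y'\|\le1$.

**Step 2. Distance.** Draw $(a,b)$ with probability $\lambda_a|V_{ba}|^2$, and let $\xi=\log(\lambda_a/\mu_b)$. Then $\mathbb E\xi=\mathrm{KL}(\rho,\sigma)$. Also $\mathbb E\max(-\xi,0)\le\mathbb Ee^{-\xi}\le1$. Thus $\mathbb E\max(\xi,0)\le\mathrm{KL}(\rho,\sigma)+1$. By Markov's inequality,
$$
\|y-y'\|^2=\mathbb E\Big(\frac{\lambda_a}{\tilde\mu_b+\lambda_a}\Big)^2\le\mathbb P(\xi>L)+e^{-2L}\le\frac{\mathrm{KL}(\rho,\sigma)+1}L+e^{-2L}.
$$

**Step 3. Domination.** The coefficient matrix of $y'$ is $\operatorname{diag}(\tilde\mu)^{1/2}Z$, where
$$
Z_{ba}=V_{ba}\frac{\sqrt{\tilde\mu_b\lambda_a}}{\tilde\mu_b+\lambda_a}.
$$
Equivalently, $Z=\int_0^\infty P_sVR_s\,ds$, with $P_s=\operatorname{diag}(\sqrt{\tilde\mu_b}\,e^{-s\tilde\mu_b})$ and $R_s=\operatorname{diag}(\sqrt{\lambda_a}\,e^{-s\lambda_a})$. We have $\int_0^\infty P_s^2\,ds=I/2$, $\int_0^\infty R_s^2\,ds=I/2$ and $\|V\|\le1$. The Cauchy–Schwarz inequality gives $\|Z\|\le1/2$. In the basis $(h_b)$, the marginal of $y'$ is therefore
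$$
\operatorname{diag}(\tilde\mu)^{1/2}ZZ^*\operatorname{diag}(\tilde\mu)^{1/2}\preceq\operatorname{diag}(\tilde\mu)=e^{2L}\sigma.\qquad∎
$$
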